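\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Alt}{Alt}
\DeclareMathOperator{\BBir}{BBir}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Fun}{Fun}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Sys}{Sys}
\newcommand{\cO}{\mathcal O}
\newcommand{\cJ}{\mathcal J}
\newcommand{\fX}{\mathfrak X}
\newcommand{\bS}{\mathbb S}
\newcommand{\RG}{\mathrm R\Gamma}

\begin{document}
\title{Parity of birational permutations and its odd primary analogs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent
{\bf Abstract.} Let $k$ be a finite field of characteristic $p$ which is not a prime field. We prove a trace formula for the first mod $p$ characteristic class, of degree $2p-3$, of the action of a group on the rational points of a projective $k$-scheme. For $p=2$ this class is the sign. The formula shows that the class vanishes when the structure sheaf is acyclic. It is unconditional for automorphisms in all dimensions and for birational permutations of smooth varieties of dimension at most $3$. For birational permutations in higher dimension it uses resolution of singularities. With this input it settles Cantat's parity problem for all projective spaces.

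\section*{Preface}

A birational self-map of a variety over a finite field $k$ is a {\it birational permutation} if it and its inverse are defined at all $k$-valued points. Cantat \cite{C} studied which permutations of $\mathbb P^n(k)$, $n\ge2$, arise from such maps, and showed that all of them do when $|k|$ is odd. When $4$ divides $|k|$, his methods left open whether an odd permutation can arise.

For $n=2$ the answer is negative, by Asgarli--Lai--Nakahara--Zimmermann \cite{ALNZ} and Genevois--Lonjou--Urech \cite{GLU}. Both proofs use generators of the plane Cremona group. We replace generators by a trace formula, which expresses the sign in terms of the cohomology of the structure sheaf in every dimension. The formula also shows that the parity phenomenon has a counterpart in each odd characteristic.

One limitation must be stated at the outset. For birational permutations in dimension $n\ge4$ we need every projective $n$-fold over $k$ to have a resolution of singularities. Perry and Schreieder sketch a proof of this for $p$ large relative to $n$. They also report that a Lean project containing a proof in arbitrary positive characteristic has been released (\cite{PS}, Thm.\ 1 and Rmk.\ 2). We have not examined that project. So we keep resolution as an explicit hypothesis wherever it is used, and our solution of the parity problem for $n\ge4$ is conditional on it. All the other results we quote are standard or published.

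\section{Introduction}\label{S1}

Throughout, $p$ is a prime, $m\ge2$ is an integer, and
$$q:=p^m,\qquad k:=\mathbb F_q,\qquad d:=2p-3.$$
A variety is an integral separated $k$-scheme of finite type. Let $\BBir(X)$ be the group of birational permutations of a variety $X$. Its elements are local isomorphisms at all points of $X(k)$.

Let $\bS$ be the $p$-local sphere spectrum. We have $\pi_i\bS=0$ for $0<i<d$ and $\pi_d\bS=\mathbb F_p\eta$, where $\eta$ is the Hopf map if $p=2$ and is the element usually called $\alpha_1$ if $p$ is odd.

Let $G$ be a group and $E$ a spectrum with $\pi_iE=0$ for $0<i<d$. A map $t:BG\to\Omega^\infty E$ has a class $[t]\in H^d(G,\pi_dE)$: translate $t$ to the zero component and compose with the Postnikov truncation to $K(\pi_dE,d)$. The groupoid $\mathrm{Fin}$ of finite sets maps canonically to $\Omega^\infty\bS$. Hence each finite $G$-set $S$ has a class
$$\varepsilon(S)\in H^d(G,\mathbb F_p),$$
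which is additive for disjoint unions. If $p=2$, then $\varepsilon(S)\in\mathrm{Hom}(G,\mathbb F_2)$ is the sign. If $G=\mathbb Z/p$ acts on itself by translations, then $\varepsilon(G)\neq0$, because the transfer $\pi_d^{\mathrm s}(B\mathbb Z/p)\to\pi_d\bS$ is onto by \cite{KP}.

\begin{definition}\label{D1}
{\bf (1)} A projective $k$-scheme $X$ is acyclic if $H^0(X,\cO_X)=k$ and $H^i(X,\cO_X)=0$ for all $i>0$.

\smallskip
{\bf (2)} By $\Res(n)$ we mean the statement that for each projective variety $Z$ over $k$ of dimension $n$ there is a proper birational morphism from a smooth variety to $Z$.
\end{definition}

The statement $\Res(n)$ holds for $n\le3$ by \cite{CP}; for $n\ge4$ see the Preface. Smooth projective rational varieties are acyclic by \cite{CR}, Thm.\ 1. So are all complete intersections in $\mathbb P^N_k$ whose degrees add up to at most $N$.

\begin{theorem}\label{T1}
Let $X$ be a projective $k$-scheme and $G$ a group. Suppose that we are in one of the following two situations.

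\medskip
{\bf (1)} The group $G$ acts on $X$ by $k$-automorphisms.

\smallskip
{\bf (2)} The scheme $X$ is a smooth variety of dimension $n\ge1$, $\Res(n)$ holds, and $G$ is a subgroup of $\BBir(X)$.

\medskip\noindent
If $X$ is acyclic, then $\varepsilon\bigl(X(k)\bigr)=0$ in $H^{2p-3}(G,\mathbb F_p)$.
\end{theorem}

Without acyclicity, the class still depends only on the function field.

\begin{theorem}\label{T2}
Suppose that $\Res(n)$ holds. Let $K$ be the function field of a variety of dimension $n\ge1$. There is a class $\varepsilon_K\in H^{2p-3}\bigl(\Aut(K/k),\mathbb F_p\bigr)$ whose restriction to $\BBir(X)$ is $\varepsilon\bigl(X(k)\bigr)$ for every smooth projective model $X$ of $K$.
\end{theorem}

Thus for $p=2$ the sign extends to a character of the whole group of birational self-maps, and it is invariant under birational conjugation. For surfaces the invariance is \cite{ALNZ}, Thm.\ 1.2. For rational surfaces the extension of the sign, and its vanishing on birational permutations, are due to \cite{GLU}. We know of no earlier version of either theorem for odd $p$.

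\begin{corollary}\label{C1}
Suppose that $p=2$, $n\ge2$, and $\Res(n)$ holds. Then the permutations of $\mathbb P^n(k)$ induced by $\BBir(\mathbb P^n_k)$ are exactly the even ones.
\end{corollary}

\begin{corollary}\label{C2}
Let $X$ be acyclic and let $G$ be as in Theorem \ref{T1}(1) or (2). If $g\in G$ has order $p$, then the number of points of $X(k)$ fixed by $g$ is congruent to $|X(k)|$ modulo $p^2$.
\end{corollary}

The hypothesis $m\ge2$ is needed in every dimension (Example \ref{EX1}).

Our trace formula, Theorem \ref{T3}, is a higher analog of Fulton's formula \cite{F}, which computes $|X(k)|$ modulo $p$ as the trace of Frobenius on $\RG(X,\cO_X)$. The idea of regarding point counts as maps of spectra appears in \cite{CWZ}. The new ingredient here is the following. Since $m\ge2$, the $q$-th power map is a composite of two non-trivial powers of the $p$-th power map. In low degrees, each of the two factors can be used to pass between the two $k$-module structures of the dual Steenrod algebra. The cyclic symmetry of traces then lifts the trace of Frobenius to a spectrum in which $\eta$ survives.

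Section \ref{S2} constructs these two comparison maps.

Section \ref{S3} defines Frobenius systems and their traces.

Section \ref{S4} attaches Frobenius systems to sheaves of ideals and localizes their traces at rational points.

Section \ref{S5} proves the trace formula and the two theorems.

Section \ref{S6} deduces the corollaries.

\section{Two comparison maps}\label{S2}

We identify rings with their Eilenberg--Mac Lane spectra and use the language of \cite{L1}. Consider the $E_\infty$-ring
$$R:=\tau_{\le d+1}(k\otimes_{\bS}\mathbb F_p).$$
Its homotopy groups are those of the dual Steenrod algebra in degrees at most $2p-2$, tensored with $k$. So they are finite, $\pi_0R=k$, and $\pi_iR=0$ for $2\le i\le d$.

Let $\alpha:k\to R$ be the left unit. As $k$ is \'etale over $\mathbb F_p$, the right unit $\mathbb F_p\to R$ extends uniquely to an $E_\infty$-map $\beta:k\to R$ which induces $c\mapsto c^p$ on $\pi_0$ (\cite{L1}, Sect.\ 7.5). We write $\alpha^*$ and $\beta^*$ for the extensions of scalars. Both commute with limits, since $R$ is a perfect $k$-module through either map.

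\begin{lemma}\label{L1}
Let $e:\bS\to E$ and $u:E\to k$ be maps of spectra such that $ue$ is the unit and $\alpha u\simeq\beta u$. Then $e\eta\neq0$ in $\pi_dE$.
\end{lemma}

\begin{proof}
Let $C$ be the cofiber of $\eta$ and let $v:C\to\mathbb F_p$ extend the unit. Let $P$ be the Steenrod operation $\mathrm{Sq}^2$ if $p=2$ and $P^1$ if $p$ is odd. It is classical that $Pv\neq0$.

The $k$-linear extension $k\otimes_{\bS}\mathbb F_p\to\Sigma^{d+1}k$ of $P$ factors through a map $\theta:R\to\Sigma^{d+1}k$. We have $\theta\alpha\simeq0$, because $\theta\alpha$ is a $k$-linear map $k\to\Sigma^{d+1}k$.

Suppose that $e\eta=0$, so that $e$ extends to $\bar e:C\to E$. As $H^0(C,k)=k$, the map $u\bar e$ is the composite of $v$ with $\mathbb F_p\to k$. Hence $\theta\beta u\bar e$ is the image of $Pv$ in $H^{d+1}(C,k)$, which is non-zero. This contradicts $\theta\beta u\simeq\theta\alpha u\simeq0$.
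\end{proof}

Let $\mathcal F$ be the abelian category of functors from finite dimensional $k$-vector spaces to $k$-vector spaces. Let $S^j\in\mathcal F$ be the $j$-th symmetric power, and let $I^{(h)}$ be the $h$-th Frobenius twist of $S^1$. By Franjou--Lannes--Schwartz (\cite{FLS}; see also \cite{FFSS}, Sect.\ 6), the group $\Ext^i_{\mathcal F}(I^{(h)},S^{p^h})$ is $k$ if $2p^h$ divides $i$ and is $0$ otherwise. We only need that
\begin{equation}\label{EQ1}
\Ext^i_{\mathcal F}(I^{(h)},S^{p^h})=0\quad\text{for }h\ge1\text{ and }0<i<2p.
\end{equation}
Let $r:=q/p$. Let $\mathrm{Fr}:S^1\to S^q$ be given by $v\mapsto v^q$.

\begin{proposition}\label{PR1}
There are natural transformations
$$\mu:\beta^*S^1\to\alpha^*S^p\qquad\text{and}\qquad\rho:\alpha^*S^1\to\beta^*S^r$$
of functors from $k$-vector spaces to $R$-modules for which the composites
$$\alpha^*S^1\xrightarrow{\rho}\beta^*S^r\xrightarrow{\mu}\alpha^*(S^p\circ S^r)\to\alpha^*S^q,$$
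$$\beta^*S^1\xrightarrow{\mu}\alpha^*S^p\xrightarrow{\rho}\beta^*(S^r\circ S^p)\to\beta^*S^q$$
are naturally homotopic to $\alpha^*\mathrm{Fr}$ and $\beta^*\mathrm{Fr}$, respectively.
\end{proposition}

\begin{proof}
All these functors commute with filtered colimits, so we may restrict to finite dimensional spaces. Let $(\gamma,\delta,j)$ be one of the triples
$$(\beta,\alpha,p),\quad(\alpha,\beta,r),\quad(\alpha,\alpha,q),\quad(\beta,\beta,q).$$
As $m\ge2$, we have $j=p^h$ with $h\ge1$.

By adjunction, a map $\gamma^*S^1\to\delta^*S^j$ is a map $S^1\to\gamma_*\delta^*S^j$ in the derived category of $\mathcal F$. In all four cases $T:=\pi_0(\gamma_*\delta^*S^j)$ is $S^j$ with $c\in k$ acting as $c^j$. Thus $v\mapsto v^j$ is a morphism $S^1\to T$, and $\Ext^i_{\mathcal F}(S^1,T)\cong\Ext^i_{\mathcal F}(I^{(h)},S^{p^h})$.

Each $\pi_i(\gamma_*\delta^*S^j)$ is a finite direct sum of copies of $T$, and it is $0$ for $i>2p-2$. We lift $S^1\to T$ along the Postnikov tower. At stage $i$, with $1\le i\le2p-2$, the obstruction lies in a sum of copies of $\Ext^{i+1}_{\mathcal F}(S^1,T)$ and the indeterminacy lies in a sum of copies of $\Ext^i_{\mathcal F}(S^1,T)$. Both vanish by Equation (\ref{EQ1}). So $v\mapsto v^j$ has a lift, which is unique up to homotopy.

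Existence for the first two triples gives $\mu$ and $\rho$. Uniqueness for the last two gives the homotopies.
\end{proof}

We fix $\mu$, $\rho$, and the two homotopies.

\section{Frobenius systems and their traces}\label{S3}

A {\it pair} $\mathbf C=(\mathcal C,\psi)$ consists of a small idempotent complete $\bS$-linear stable $\infty$-category and an exact endofunctor of it. A morphism $(\mathcal C,\psi)\to(\mathcal C',\psi')$ is an exact functor $\Phi$ together with a natural transformation $\psi'\Phi\to\Phi\psi$. Finite products of pairs are also coproducts. Pairs have a tensor product, with unit $\mathbf1:=(\Perf(\bS),\mathrm{id})$.

We put $\mathcal C_k:=\mathcal C\otimes\Perf(k)$ and $\mathcal C_R:=\mathcal C\otimes\Perf(R)$. The functors $\alpha^*,\beta^*:\mathcal C_k\to\mathcal C_R$ commute with $\psi$ and with all morphisms of pairs.

\begin{definition}\label{D2}
Let $\iota:M'\to M$ be a morphism in $\mathcal C_k$. A Frobenius system, or simply a system, on $\iota$ consists of morphisms
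$$F:\psi^mM\to M',\qquad\mu:\psi\beta^*M\to\alpha^*M',\qquad\rho:\psi^{m-1}\alpha^*M\to\beta^*M'$$
and of homotopies
$$\mu\circ\psi(\beta^*\iota\circ\rho)\simeq\alpha^*F,\qquad\rho\circ\psi^{m-1}(\alpha^*\iota\circ\mu)\simeq\beta^*F.$$
A system on $M$ is a system on $\mathrm{id}_M$.
\end{definition}

Objects of $\mathcal C_k$ equipped with a system form a stable $\infty$-category $\Sys(\mathbf C)$, functorial in $\mathbf C$. Its cofiber sequences are detected in $\mathcal C_k$.

Given a factorization $M'\to M''\to M$ of $\iota$, composition with $M'\to M''$ turns a system on $\iota$ into a system on $M''\to M$. In particular, a system on $\iota$ yields a system on $M$, which we say {\it factors through} $\iota$. The space of systems on $0\to M$ is contractible, and we call the resulting system on $M$ the {\it null system}. A null-homotopy of $\iota$ is a factorization of $\iota$ through $0$. So it identifies any system which factors through $\iota$ with the null system.

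We now define traces; see \cite{HSS} for the functoriality and the additivity of Hochschild homology with coefficients. Consider the $k$-linear, respectively $R$-linear, coends
$$H_k(\mathbf C):=\int^{M\in\mathcal C_k}\hom(\psi^mM,M),\qquad H_R(\mathbf C):=\int^{M\in\mathcal C_R}\hom(\psi^mM,M),$$
$$H'_R(\mathbf C):=\int^{M_1,M_2\in\mathcal C_R}\hom(\psi M_2,M_1)\otimes_R\hom(\psi^{m-1}M_1,M_2).$$
The functors $\alpha^*$ and $\beta^*$ induce maps of spectra $H_k(\mathbf C)\to H_R(\mathbf C)$. The first identifies $H_R(\mathbf C)$ with $\alpha^*H_k(\mathbf C)$. Composing in the two possible orders gives maps $c_1,c_2:H'_R(\mathbf C)\to H_R(\mathbf C)$, which are equivalences by the Yoneda lemma. We define
$$E(\mathbf C):=H_k(\mathbf C)\times_{H_R(\mathbf C)\times H_R(\mathbf C)}H'_R(\mathbf C),$$
using $(\alpha^*,\beta^*)$ and $(c_1,c_2)$. A morphism of pairs which induces an equivalence on $H_k$ therefore induces an equivalence on $E$.

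A system on $M$ gives a point of $\Omega^\infty E(\mathbf C)$, formed by the class of $F$, the class of $\mu\otimes\rho$, and the two homotopies. We obtain a map
$$\tau:\Sys(\mathbf C)^{\simeq}\to\Omega^\infty E(\mathbf C),$$
natural in $\mathbf C$. On null systems $\tau$ is null-homotopic, naturally in $M$ and $\mathbf C$, because all their data factor through the zero spectra $\hom(-,0)$.

For $\mathbf C=\mathbf1$ we have $H_k=k$ and $H_R=H'_R=R$, and $c_1,c_2$ are the identity. Hence $E(\mathbf1)$ is the fiber of $\alpha-\beta:k\to R$. So $\pi_iE(\mathbf1)=0$ for $0<i<d$, and $\Lambda:=\pi_dE(\mathbf1)\cong\pi_{d+1}R$ is an $\mathbb F_p$-vector space. For an object $\mathcal V$ of $\Sys(\mathbf1)$ with an action of $G$, i.e., for a map $BG\to\Sys(\mathbf1)^{\simeq}$, we put
$$c(\mathcal V):=[\tau(\mathcal V)]\in H^d(G,\Lambda).$$
This class vanishes if the action is trivial or if $\mathcal V$ is equivariantly null.

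\begin{lemma}\label{L2}
{\bf (1)} For a $G$-equivariant cofiber sequence $\mathcal V'\to\mathcal V\to\mathcal V''$ in $\Sys(\mathbf1)$ we have $c(\mathcal V)=c(\mathcal V')+c(\mathcal V'')$.

\smallskip
{\bf (2)} Let $\mathcal K$ be a system on $k$ with $F=\mathrm{id}$. There is a non-zero $\lambda\in\Lambda$ such that $c(\mathcal K^{\oplus S})=\varepsilon(S)\lambda$ for each group $G$ and each finite $G$-set $S$.
\end{lemma}

\begin{proof}
The functors $\Sys^{\simeq}$ and $E$ preserve finite products. Hence $\oplus:\mathbf1\times\mathbf1\to\mathbf1$ induces the addition of $E(\mathbf1)$, and $\tau$ is a map of $E_\infty$-monoids.

For part (1), let $\mathbf D:=\bigl(\Fun(\Delta^1,\Perf(\bS)),\mathrm{id}\bigr)$, so that $\Sys(\mathbf D)=\Fun\bigl(\Delta^1,\Sys(\mathbf1)\bigr)$. By the additivity of Hochschild homology, the morphism $(\text{source},\text{cofiber}):\mathbf D\to\mathbf1\times\mathbf1$ is an equivalence on $H_k$, hence on $E$. It has the section $(M',M'')\mapsto(M'\to M'\oplus M'')$, whose composite with the target functor is $\oplus$. So on $E(\mathbf D)$ the target is the sum of the source and the cofiber. Part (1) follows from the naturality of $\tau$.

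For part (2), let $e:\bS\to E(\mathbf1)$ be given by $\tau(\mathcal K)$. As $\mathrm{Fin}$ is the free $E_\infty$-monoid on a point, the map $S\mapsto\tau(\mathcal K^{\oplus S})$ is the composite of $\mathrm{Fin}\to\Omega^\infty\bS$ with $\Omega^\infty e$. So the formula holds with $\lambda:=e\eta$. The image of $e$ in $H_k(\mathbf1)=k$ is the trace of $\mathrm{id}_k$. Thus $\lambda\neq0$ by Lemma \ref{L1}.
\end{proof}

The next lemma uses the standard fact that a long composite of pointwise null maps of diagrams is null.

\begin{lemma}\label{L3}
Let $L$ be a simplicial set of dimension at most $d$ and let $v\mapsto\mathbf C_v$ be an $L$-indexed diagram of pairs. Let $M_{d+1}\to\cdots\to M_1\to M_0$ be morphisms in $\lim_L(\mathcal C_v)_k$, each of which is null-homotopic at every vertex. Suppose that $\mathcal M\in\lim_L\Sys(\mathbf C_v)$ is induced by a compatible family of systems on $M_{d+1}\to M_0$. Then $\tau(\mathcal M)$ lies in the zero component of $\lim_L\Omega^\infty E(\mathbf C_v)$.
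\end{lemma}

\begin{proof}
For an object $M$ of the limit category we have $\hom(M,M_0)=\lim_L\hom(M_v,M_{0,v})$. The skeleta of $L$ give a filtration of this spectrum, natural in $M$, with $d+1$ layers. Each layer is a product of shifts of the spectra $\hom(M_v,M_{0,v})$.

Precomposition with $M_{i+1}\to M_i$ is zero on the homotopy groups of all layers, so it raises the filtration. After $d+1$ steps the class of $\mathrm{id}_{M_0}$ becomes $0$. Thus $M_{d+1}\to M_0$ is null-homotopic in the limit category. Consequently $\mathcal M$ is equivalent to the family of null systems on $M_0$, on which $\tau$ is null-homotopic.
\end{proof}

\section{Systems on projective spaces}\label{S4}

We fix $N\ge1$. Let $\mathbb P^N_{\bS}$ be the projective space obtained by gluing the spectra of the usual monoid algebras over $\bS$ (\cite{L2}, Sect.\ 5.4). Raising monomials to the $p$-th power defines an endomorphism $[p]$ of it. Over $k$, the iterate $[p]^m$ is the Frobenius endomorphism of $\mathbb P^N_k$.

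Each torus orbit of $\mathbb P^N_{\bS}$ is a split torus. Let $Q$ be the disjoint union of the $(q-1)$-torsion subgroups of these tori. The map $i:Q\to\mathbb P^N_{\bS}$ comes from maps of pointed monoids, so it commutes with $[p]$. It identifies $Q_k$ with the discrete scheme $\mathbb P^N(k)$. We obtain pairs and morphisms of pairs
$$\mathbf P:=\bigl(\Perf(\mathbb P^N_{\bS}),[p]^*\bigr),\qquad\mathbf Q:=\bigl(\Perf(Q),[p]^*\bigr),\qquad\mathbf Q\xleftarrow{\,i^*\,}\mathbf P\xrightarrow{\,\RG\,}\mathbf1.$$

\begin{lemma}\label{L4}
For $a,b\ge0$, the restriction $\mathbf P^{\otimes(a+b)}\to\mathbf Q^{\otimes a}\otimes\mathbf P^{\otimes b}$ induces an equivalence on $E$.
\end{lemma}

\begin{proof}
It suffices to show, for all $a$ and $b$, that $\mathbf Q^{\otimes a}\otimes\mathbf P^{\otimes b}\to\mathbf Q^{\otimes(a+b)}$ is an equivalence on $H_k$. Let $Y:=Q_k^a\times(\mathbb P^N_k)^b$.

The Hochschild homology of $Y$ with coefficients in an endomorphism is the cohomology of the derived intersection of its graph with the diagonal. For Frobenius this intersection is transversal and equals $Y(k)$. So $H_k(\mathbf Q^{\otimes a}\otimes\mathbf P^{\otimes b})$ is concentrated in degree $0$ and has dimension $|Y(k)|$. The same holds for $H_k(\mathbf Q^{\otimes(a+b)})=k^{Y(k)}$.

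Let $y\in Y(k)$. If $\mathcal L^{-1}$ is a sufficiently ample line bundle, there is a morphism $\psi^m\mathcal L\cong\mathcal L^{\otimes q}\to\mathcal L$ which vanishes at all rational points except $y$ and is non-zero at $y$. Its class restricts to a non-zero multiple of the characteristic function of $y$. So the map on $H_k$ is onto, hence bijective.
\end{proof}

We next construct systems from ideals. In the intermediate steps we use Definition \ref{D2} for modules which need not be perfect.

Let $\Pi$ be a commutative monoid, $A$ an ordinary commutative $k[\Pi]$-algebra, and $J'\subset J$ ideals of $A$ with $J^p\subset J'$. We view modules over monoid algebras as functors on the one-object category $B\Pi$. For $j\in\{p,r,q\}$, the multiplication $S^j(J)\to J'$ carries the action of $S^j(x)$ to the action of $x^j$, for each $x\in\Pi$. We evaluate $\mathrm{Fr}$, $\mu$, and $\rho$ on the functor $J$ and compose with these multiplications. By adjunction we get
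$$\psi^mJ\to J',\qquad\psi\beta^*J\to\alpha^*J',\qquad\psi^{m-1}\alpha^*J\to\beta^*J',$$
where $\psi$ is pullback along the $p$-th power map of $\Pi$. The transformations $\mu$ and $\rho$ are natural for the linear maps $S^r(J)\to J$ and $S^p(J)\to J$. So the homotopies of Proposition \ref{PR1} make these three morphisms into a system on $J'\to J$. This system is functorial in $(\Pi,A,J,J')$.

Now let $\fX$ be a space with a sheaf $\cO$ of commutative $k$-algebras. Let $f:\fX\to(\mathbb P^N_k)^a$, $a\ge0$, be a morphism of ringed spaces over $k$. Let $\cJ'\subset\cJ$ be ideals of $\cO$ with $\cJ^p\subset\cJ'$, and suppose that $\mathrm Rf_*\cJ'$ and $\mathrm Rf_*\cJ$ are perfect.

For each toric affine open $U=\mathrm{Spec}\,k[\Pi]$, the sections over $f^{-1}(U)$ of the Godement resolutions form a cosimplicial $k[\Pi]$-algebra with two cosimplicial ideals. We apply the previous construction in each degree and totalize, using that $\alpha^*$ and $\beta^*$ commute with limits. The result is functorial in $U$, so it defines a system on
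\begin{equation}\label{EQ2}
\mathrm Rf_*\cJ'\to\mathrm Rf_*\cJ
\end{equation}
for the pair $\mathbf P^{\otimes a}$. The system is functorial in $(\fX,\cO,\cJ,\cJ')$. The functor $\RG$ on a factor $\mathbb P^N$ is the limit over its standard affine cover. So it takes the system of $f$ to the system of the composite of $f$ with the projection which omits that factor.

Taking $\cJ'=\cJ$, we regard $\mathrm Rf_*\cJ$ as an object of $\Sys(\mathbf P^{\otimes a})$. It factors through the map (\ref{EQ2}) for each $\cJ'$ as above. In particular, it is null if $\cJ^2=0$.

Let $\mathcal K\in\Sys(\mathbf1)$ be the system of the unit ideal of $k$, and let $\lambda\in\Lambda$ be as in Lemma \ref{L2}(2) for this $\mathcal K$.

\section{The trace formula}\label{S5}

Let $X$ and $G$ be as in Theorem \ref{T1}(1) or (2), with $X$ not necessarily acyclic. We fix a closed embedding $X\subset\mathbb P^N_k$. Let $S:=X(k)$ and let $I\subset\cO_X$ be the ideal of $S$.

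We first define a ringed space $\fX$ with an action of $G$ and a morphism $\pi:\fX\to X$. In situation (1) let $\fX:=X$. In situation (2) let $K$ be the function field of $X$. By Chow's lemma and $\Res(n)$, the smooth proper models of $K$ are cofinal among all proper models. We let $\fX$ be their inverse limit, i.e., the Riemann--Zariski space of $K/k$. The whole group $\Aut(K/k)$ acts on it.

In both situations let $\cJ:=I\cO_{\fX}$. This ideal is $G$-stable, as $G$ permutes the local rings of the points of $S$. For a finite non-empty subset $\sigma$ of $G$ let
$$\pi_\sigma:=(\pi\circ g^{-1})_{g\in\sigma}:\fX\to(\mathbb P^N_k)^\sigma.$$

\begin{lemma}\label{L5}
For each $j\ge0$ we have $\mathrm R\pi_*\cJ^j=I^j$, and all the complexes $\mathrm R\pi_{\sigma*}\cJ^j$ are perfect.
\end{lemma}

\begin{proof}
Only situation (2) needs an argument. For a proper birational morphism $h:Y'\to Y$ of smooth varieties we have $\mathrm Rh_*\cO_{Y'}=\cO_Y$ by \cite{CR}, Thm.\ 1.

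Let $Y$ be a smooth proper model which dominates the blow-up of $X$ along $S$, so that $I\cO_Y$ is invertible. Cohomology on $\fX$ is the colimit of the cohomology on the models. By the projection formula, the derived direct image of $\cJ^j$ on $Y$ is therefore $I^j\cO_Y$. Taking for $Y$ the blow-up itself gives the first assertion. Taking a $Y$ through which $\pi_\sigma$ factors gives the second.
\end{proof}

The next proof uses the filtration of Koszul complexes from \cite{S}, Ch.\ IV.

\begin{lemma}\label{L6}
There is an integer $j_0\ge0$ with the following property. For all $j\ge j_0$, all $\sigma$, all $g\in\sigma$, and all $x\in\mathbb P^N(k)$, the map $\mathrm R\pi_{\sigma*}\cJ^{j+N}\to\mathrm R\pi_{\sigma*}\cJ^j$ becomes null-homotopic after derived restriction to $\{x\}\times(\mathbb P^N_k)^{\sigma\setminus\{g\}}$.
\end{lemma}

\begin{proof}
By equivariance we may assume that $g=1$. If $x\notin S$, both restrictions are $0$. So let $x\in S$. Let $(A,\mathfrak m)$ be the local ring of $X$ at $x$, and let $t=(t_1,\ldots,t_N)$ be affine coordinates of $\mathbb P^N_k$ centered at $x$. They generate $\mathfrak m$.

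The inverses of the elements of $\sigma$ are defined at $x$, so $\pi_\sigma$ factors through $\pi$ over a neighborhood of $x$. By Lemma \ref{L5} and the projection formula, the restriction of $\mathrm R\pi_{\sigma*}\cJ^j$ is the direct image of the Koszul complex $K_\bullet(t;\mathfrak m^j)$ under the resulting morphism $\mathrm{Spec}\,A\to(\mathbb P^N_k)^{\sigma\setminus\{1\}}$. As $S$ is finite, it suffices to show that for large $j$ the inclusion $K_\bullet(t;\mathfrak m^{j+N})\subset K_\bullet(t;\mathfrak m^j)$ factors through an exact complex of $A$-modules.

The Rees algebra $\bigoplus_{s\ge0}\mathfrak m^s$ is a finite graded module over $A[T_1,\ldots,T_N]$, with $T_i$ acting as $t_i$ in degree $1$. Its Koszul homology is finitely generated and killed by all the $T_i$. So it vanishes in all large degrees $s$. For $s=j+N$, the degree $s$ part of the Koszul complex has terms $\bigwedge^ik^N\otimes_k\mathfrak m^{j+N-i}$, $0\le i\le N$. This complex is exact for large $j$, and it lies between the two given complexes.
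\end{proof}

\begin{proposition}\label{PR2}
If $j\ge\max\bigl(j_0,(d+1)N\bigr)$, then $c\bigl(\RG(\fX,\cJ^j)\bigr)=0$.
\end{proposition}

\begin{proof}
Let $T$ be the set of couples $(\sigma',\sigma)$ of finite subsets of $G$ with $\emptyset\neq\sigma'\subset\sigma$. We order it by declaring that $(\sigma',\sigma)\le(\varsigma',\varsigma)$ if $\sigma'\subset\varsigma'\subset\varsigma\subset\sigma$. Its nerve is a subdivision of the nerve of the directed set of finite non-empty subsets of $G$, so it is contractible.

The group $G$ acts on $T$ by left translations. Let $\mathcal T$ be the Grothendieck construction of this action. The map from its nerve to $BG$ is a weak equivalence. Let $L$ be the $d$-skeleton of this nerve. Then $H^d(G,\Lambda)\to H^d(L,\Lambda)$ is injective.

We define two $\mathcal T$-indexed diagrams of pairs by
$$\mathbf A(\sigma',\sigma):=\mathbf P^{\otimes\sigma},\qquad\mathbf B(\sigma',\sigma):=\mathbf Q^{\otimes\sigma'}\otimes\mathbf P^{\otimes(\sigma\setminus\sigma')}.$$
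Elements of $G$ relabel the factors. For $(\sigma',\sigma)\le(\varsigma',\varsigma)$, both diagrams apply $\RG$ to the factors indexed by $\sigma\setminus\varsigma$. In addition, $\mathbf B$ applies $i^*$ to the factors indexed by $\varsigma'\setminus\sigma'$. We have morphisms of diagrams
$$\mathbf B\xleftarrow{\,i^*\,}\mathbf A\xrightarrow{\,\RG\,}\mathbf1,$$
the last diagram being constant.

By Section \ref{S4}, the systems $\mathrm R\pi_{\sigma*}\cJ^j$ form an object $\mathcal M$ of $\lim_L\Sys(\mathbf A)$. Its image under $\RG$ is the composite $L\to BG\to\Sys(\mathbf1)^{\simeq}$ given by the action of $G$ on $\RG(\fX,\cJ^j)$.

As $pj\ge j+(d+1)N$, the family $\mathcal M$ factors compatibly through the composite of the $d+1$ maps
$$\mathrm R\pi_{\sigma*}\cJ^{j+(l+1)N}\to\mathrm R\pi_{\sigma*}\cJ^{j+lN},\qquad0\le l\le d.$$
Since $\sigma'\neq\emptyset$, Lemma \ref{L6} shows that each of these maps becomes null-homotopic in $\mathbf B(\sigma',\sigma)_k$. By Lemma \ref{L3}, the image of $\tau(\mathcal M)$ in $\lim_L\Omega^\infty E(\mathbf B)$ lies in the zero component.

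The map $E(\mathbf A)\to E(\mathbf B)$ is an equivalence by Lemma \ref{L4}. So $\tau(\mathcal M)$ lies in the zero component of $\lim_L\Omega^\infty E(\mathbf A)$. Applying $\RG$, we find that the composite $L\to BG\to\Omega^\infty E(\mathbf1)$ is null-homotopic. The proposition follows.
\end{proof}

\begin{theorem}\label{T3}
In $H^d(G,\Lambda)$ we have the identity
$$c\bigl(\RG(\fX,\cO_{\fX})\bigr)=\varepsilon\bigl(X(k)\bigr)\lambda.$$
\end{theorem}

\begin{proof}
For $j\ge1$ the ideal $\cJ^j/\cJ^{j+1}$ of $\cO_{\fX}/\cJ^{j+1}$ has square zero. So the system on its cohomology is equivariantly null. By Lemma \ref{L2}(1), the class $c\bigl(\RG(\fX,\cJ^j)\bigr)$ does not depend on $j\ge1$. By Proposition \ref{PR2} it is $0$. A second application of Lemma \ref{L2}(1) gives
$$c\bigl(\RG(\fX,\cO_{\fX})\bigr)=c\bigl(\RG(\fX,\cO_{\fX}/\cJ)\bigr).$$

The support of $\cO_{\fX}/\cJ$ is the disjoint union of the fibers of $\pi$ over $S$, and $G$ permutes these fibers as it permutes $S$. The resulting equivariant map of algebras $k^S\to\Gamma(\fX,\cO_{\fX}/\cJ)$ induces a map of systems $\mathcal K^{\oplus S}\to\RG(\fX,\cO_{\fX}/\cJ)$. It is an equivalence by Lemma \ref{L5}. We conclude by Lemma \ref{L2}(2).
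\end{proof}

\subsection{Proof of Theorem \ref{T1}}
If $X$ is acyclic, then by Lemma \ref{L5} the unit $\mathcal K\to\RG(\fX,\cO_{\fX})$ is an equivalence of systems. It is equivariant for the trivial action on $\mathcal K$. So the left hand side in Theorem \ref{T3} is $0$. As $\lambda\neq0$, we get $\varepsilon\bigl(X(k)\bigr)=0$.

\subsection{Proof of Theorem \ref{T2}}
Choose an $\mathbb F_p$-linear form $\ell:\Lambda\to\mathbb F_p$ with $\ell(\lambda)=1$. Let $\fX$ be the Riemann--Zariski space of $K/k$. As in the proof of Lemma \ref{L5}, the complex $\RG(\fX,\cO_{\fX})$ is the cohomology of any smooth proper model, so it is perfect. Its system and the action of $\Aut(K/k)$ on it involve no choice of model. By Theorem \ref{T3}, the class $\varepsilon_K:=\ell_*c\bigl(\RG(\fX,\cO_{\fX})\bigr)$ has the required property.

\section{Applications}\label{S6}

\subsection{Proof of Corollary \ref{C1}}
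By Theorem \ref{T1}(2), the image $H$ of $\BBir(\mathbb P^n_k)$ is contained in $\Alt\bigl(\mathbb P^n(k)\bigr)$. The opposite inclusion goes back to \cite{C}; see also \cite{ALNZ}, Sect.\ 2 for $n=2$. We include a short proof. It combines Cantat's fiberwise rotations with the device, used for affine spaces in \cite{BGV}, Sect.\ 8, of obtaining a $3$-cycle as a commutator of selective shifts.

Write $\mathbb P^n_k=\mathbb P(\mathbb F_{q^2}\oplus k^{n-1})$, with coordinates $(z,w_1,\ldots,w_{n-1})$. Let $\nu(z)$ be the norm form of $\mathbb F_{q^2}/k$, and let the norm one torus $\mathbb T$ act by multiplication on $z$. The group $\mathbb T(k)$ is cyclic of order $q+1$. As $\gcd(q+1,q-1)=1$, a generator $t$ of it acts as a $(q+1)$-cycle on the rational points of the line $w=0$.

The curve $\mathbb T$ is isomorphic to an open subset of $\mathbb P^1_k$. So there is a rational map $\theta:\mathbb A^1_k\dashrightarrow\mathbb T$, defined at $0$ and $1$, with $\theta(0)=1$ and $\theta(1)=t$.

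Let $D$ be a norm form of $\mathbb F_{q^n}/k$ evaluated at $(\nu(z),w_1^2,\ldots,w_{n-1}^2)$. It is $\mathbb T$-invariant, has degree $2n$, and has no zero in $\mathbb P^n(k)$. Hence
$$\chi:=\prod_{i=1}^{n-1}\Bigl(1-\bigl(w_i^{2n}/D\bigr)^{q-1}\Bigr)$$
is a $\mathbb T$-invariant rational function which is regular on $\mathbb P^n(k)$. There it equals the characteristic function of the line $w=0$.

The map $x\mapsto\theta(\chi(x))\cdot x$ has the inverse $x\mapsto\theta(\chi(x))^{-1}\cdot x$, so it belongs to $\BBir(\mathbb P^n_k)$. It induces a cycle whose support is the set of rational points of a line. A suitable conjugate by $\mathrm{PGL}_{n+1}(k)$ is supported on a second line which meets the first in one point. The commutator of the two cycles is a $3$-cycle. As $H$ is $2$-transitive, Jordan's theorem gives $\Alt\bigl(\mathbb P^n(k)\bigr)\subset H$.

\subsection{Proof of Corollary \ref{C2}}
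Suppose that $g$ has $s$ orbits of length $p$ on $X(k)$. In $H^d(\langle g\rangle,\mathbb F_p)$ we have $\varepsilon\bigl(X(k)\bigr)=s\,\varepsilon(\langle g\rangle)$ and $\varepsilon(\langle g\rangle)\neq0$. So Theorem \ref{T1} gives $p\mid s$. Hence the number $ps$ of points moved by $g$ is divisible by $p^2$.

\begin{example}\normalfont\label{EX1}
Over the prime field $\mathbb F_p$, let $g$ act on $\mathbb P^1\times\mathbb P^{n-1}$ by $x\mapsto x+1$ on the first factor. It has $1+p+\cdots+p^{n-1}$ orbits of length $p$ on the rational points, a number prime to $p$. So Theorem \ref{T1} and Corollary \ref{C2} fail for $m=1$, for every $p$ and every $n\ge1$.
\end{example}

\end{document}
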